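\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{notdef}[theorem]{Notation-Definition}
\numberwithin{equation}{section}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\FF{\mathbb{F}}
\def\XX{\mathbb{X}}
\def\TT{\mathbb{T}}
\def\calE{\mathcal{E}}
\def\calL{\mathcal{L}}
\def\calO{\mathcal{O}}
\def\calP{\mathcal{P}}
\def\calR{\mathcal{R}}
\def\calW{\mathcal{W}}
\def\gm{\mathfrak{m}}
\def\ve{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gh}{Gh}
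\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dfc}{def}

\begin{document}
\title{Ghost slopes for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ghost conjecture of Bergdall and Pollack describes the $U_p$-slopes of modular forms through dimensions of classical spaces. We prove an analogue, with a logarithmic error, for definite unitary groups of any rank $n$. If $p$ is large in terms of $n$, the slope vectors of the overconvergent eigenforms of any Diophantine $\ZZ_p$-valued weight can be matched one by one with the weights of a Verma module. Nothing is assumed about the residual representation at $p$, and the error does not depend on the tame level. For classical forms with regular tame nebentypus, the Verma module is replaced by the algebraic representation.
\end{abstract}
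\keywords{Slopes, ghost conjecture, eigenvarieties, $p$-adic exponents}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime and $v$ the valuation with $v(p)=1$. The slopes of a space of modular forms are the valuations of its $U_p$-eigenvalues. Bergdall and Pollack \cite{BP1,BP2} conjectured that, under a regularity hypothesis, they are given by an explicit ghost series built from dimensions of classical spaces. Liu, Truong, Xiao and Zhao \cite{LTXZ1,LTXZ2} proved this when the residual representation is reducible and very generic at $p$. In that case it yields, among other things,
\begin{enumerate}
\item the Gouv\^ea--Mazur conjecture,
\item Gouv\^ea's conjectures on the size and the distribution of slopes, and
\item the finiteness of the set of components of the eigencurve.
\end{enumerate}
Ren \cite{Ren} examined the behavior of ghost series under direct sums, a question which arises once several Serre weights contribute. See \cite{Wa,BP3} for recent developments.

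Much less is known for $\GL_n$ with $n\geq3$. Chenevier \cite{Ch1} bounded the Newton polygon of $U_p$ from below. Ye \cite{Ye}, extending estimates of Liu, Wan and Xiao \cite{LWX}, obtained lower and upper bounds of order $x^{1+2/(n(n-1))}$ at suitable weights, with different constants. In rank two, the classical forms are those of smallest slope, and this produces vertices of the Newton polygon. In higher rank the slopes of classical and non-classical forms are interlaced, and that source of vertices is lost.

In this paper we locate every individual slope in every rank, up to a logarithmic error. We first introduce the objects in the statement; details are in \S\ref{S2}.

Consider a definite unitary group of rank $n\geq2$ which is $\GL_n(\QQ_p)$ at a place above $p$. Fix a tame level and a non-Eisenstein maximal ideal $\gm$ of the Hecke algebra. Put
\[
q_k:=(p-1)p^k,\qquad \XX:=\varprojlim_k\ZZ/q_k\ZZ=\ZZ/(p-1)\ZZ\times\ZZ_p .
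\]
Then $\XX$ is the group of continuous characters $\ZZ_p^\times\to\ZZ_p^\times$. It contains $\ZZ$ as a dense subgroup, and its torsion elements are the \emph{tame} characters. For $\kappa\in\XX^n$, let $S(\kappa)$ be the multiset of finite slope overconvergent eigenforms of weight $\kappa$ belonging to $\gm$. Weights are shifted by $\eta:=(0,-1,\dots,1-n)$, so the classical weights in $\XX^n$ are the $\ve+\lambda$ with $\ve$ tame and $\lambda\in\ZZ^n$ strictly decreasing. An eigenform $f$ has a \emph{slope vector} $s(f)=(s_1,\dots,s_n)\in\QQ^n$ of sum zero, where $s_1+\dots+s_i$ is the slope of the $i$-th normalized operator $U_{p,i}$. We write $|\cdot|$ for the sup norm on $\RR^n$.

For $\chi\in(\ZZ/(p-1)\ZZ)^n$, let $d(\chi)$ be the dimension of the space of classical forms of weight $\ve+\eta$ belonging to $\gm$, where $\ve$ is tame and $\ve+\eta\equiv\chi$. Let $\calP(\mu)$ be the number of ways to write $\mu\in\ZZ^n$ as a sum of positive roots. This is a weight multiplicity of a Verma module.

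\begin{definition}
The \emph{ghost slopes} of weight $\kappa$ form the multiset $\Gh(\kappa)$ in which $\mu\in\ZZ^n$ occurs $\calP(\mu)\,d(\kappa-\mu)$ times. It depends only on $\kappa$ modulo $p-1$.

For $h\geq1$, let $M_\kappa(h)\in[1,\infty]$ be the least integer $k\geq1$ such that no $\kappa_i-\kappa_j$ with $i\ne j$ is congruent modulo $q_k$ to an integer of absolute value at most $6nph$. We call $\kappa$ \emph{Diophantine} if $M_\kappa(h)/\log h$ is bounded as $h\to\infty$.
\end{definition}

Almost every $\kappa$ is Diophantine. So is every $\kappa$ whose differences $\kappa_i-\kappa_j$ lie outside $\ZZ\subset\XX$ and have algebraic $\ZZ_p$-components. This includes the classical weights $\ve+\lambda$ with $\ve$ \emph{regular}, that is, with the $\ve_i$ distinct.

Our main results are the following. They are proved at the end of \S\ref{S3}.

\begin{theorem}\label{main}
There are constants $p_0$ and $C$, depending only on $n$, with the following property. Let $p\geq p_0$ and $\kappa\in\XX^n$. Then there is an injection
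\[
S(\kappa)\longrightarrow\Gh(\kappa),\qquad f\longmapsto\mu(f),
\]
such that, for every $h$ with $h\geq C M_\kappa(h)$,
\begin{enumerate}
\item every $\mu\in\Gh(\kappa)$ with $|\mu|\leq h$ lies in the image;
\item if $|s(f)|\leq h$ or $|\mu(f)|\leq h$, then $|s(f)-\mu(f)|\leq C M_\kappa(h)$.
\end{enumerate}
\end{theorem}

Let $V_\lambda$ be the algebraic representation of $\GL_n$ of highest weight $\lambda-\eta$, and let $m_\lambda(\nu)$ be the multiplicity of the weight $\nu-\eta$ in it.

\begin{theorem}\label{classical}
Let $p\geq p_0$, and let $\ve+\lambda$ be a classical weight with $\ve$ tame and regular. There is a bijection $f\mapsto\nu(f)$ from the classical eigenforms of this weight to the multiset in which $\nu$ occurs $m_\lambda(\nu)\,d(\ve+\nu)$ times, such that
\[
|s(f)-(\lambda-\nu(f))|\leq C\bigl(1+\log_p(1+|\lambda|)\bigr).
\]
\end{theorem}

\begin{corollary}\label{weyl}
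Let $p\geq p_0$, let $\kappa$ be Diophantine, and put $e:=n(n-1)/2$. The following hold, with implied constants depending on all the data except $f$ and $h\geq2$.
\begin{enumerate}
\item The map $f\mapsto\mu(f)$ is bijective, and $|s(f)-\mu(f)|\ll\log(2+|\mu(f)|)$.
\item Let $\overline d$ be the mean value of $d(\kappa-\mu)$ over the root lattice. The number of slopes at most $h$ of $U_{p,1}\cdots U_{p,n-1}$ in weight $\kappa$ is
\[
\frac{\overline d\;h^e}{e!\;1!\,2!\cdots(n-1)!}+O(h^{e-1}\log h).
\]
\item A slope vector of norm at most $h$ has multiplicity $\ll h^{e-n+1}(\log h)^{n-1}$.
\end{enumerate}
\end{corollary}

\begin{remark}
A logarithmic error is needed already for $n=2$, because the near-Steinberg ranges of \cite{LTXZ1} give runs of equal slopes of logarithmic length. Unlike the ghost series in rank two, our theorems do not determine the slopes exactly. They also leave out small primes and the weights outside $\XX^n$. At an algebraic weight $\lambda$, Theorem~\ref{main} applies only for $6nph<\min_i(\lambda_i-\lambda_{i+1})$.
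\end{remark}

The proof does not estimate any Newton polygon. To the Galois representation of $f$ we attach $n$ residue classes modulo $q_k$ for each $k$, which are well defined up to an error linear in $k$. They are modeled on the $p$-adic exponents of Christol and Mebkhout \cite{CM} and on Dwork's construction of them \cite{Dw}, and the estimates behind them are of Tate--Sen type, as in \cite{BC}. The classes modulo $p-1$ are fixed by the residual representation. An induction on $k$ then shows that none of the classes can drift along a connected family. This lets us follow each eigenform to the Gauss point of the central polydisc of weight space. There we count the forms with the BGG resolution.

\section{Eigenvarieties and trianguline parameters}\label{S2}

Let $E$ be a sufficiently large finite extension of $\QQ_p(p^{1/4})$, with ring of integers $\calO$ and residue field $\FF$.

\begin{notdef}\hfill
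\begin{enumerate}
\item Let $F/F^+$ be a CM extension unramified at all finite places. Let $G/F^+$ be a unitary group of rank $n$, compact at infinity and quasi-split at all finite places. Fix a place $\mathfrak p\mid p$ which splits in $F$ and has $F^+_{\mathfrak p}=\QQ_p$, and a neat level away from $\mathfrak p$. Only the weight at $\mathfrak p$ will vary.
\item Let $\TT_\gm$ be the big Hecke algebra over $\calO$, localized at a maximal ideal whose Galois representation is absolutely irreducible. It carries a representation of $\Gal_F$ of rank $n$. Let $\rho:\Gal_{\QQ_p}\to\GL_n(\TT_\gm)$ be its restriction at a place above $\mathfrak p$. Let $\overline D$ be the \'etale $(\varphi,\Gamma)$-module of $\rho\bmod\gm$ over $\FF(\!(\pi)\!)$.
\item Let $\calE$ be the reduced eigenvariety \cite{Ch1,Ch2,BHS}, viewed as a Berkovich space. It carries the coherent sheaf of finite slope forms and characters $\delta_1,\dots,\delta_n$ of $\QQ_p^\times$. We normalize these to be the trianguline parameters of $\rho$ at non-critical classical points. The weight map to the space $\calW$ of characters of $(\ZZ_p^\times)^n$ is given by the $\delta_i|_{\ZZ_p^\times}$, and the slope vector is given by $s_i=v(\delta_i(p))$.
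\item Put $\hgt(s):=\sum_{i<n}(s_1+\dots+s_i)$. This is the slope of the compact operator $U_{p,1}\cdots U_{p,n-1}$. Eigenforms are counted with the dimensions of their generalized eigenspaces.
\end{enumerate}
\end{notdef}

We use only the following known facts.

\begin{enumerate}
\item[(E1)] (Slope decompositions \cite{Ch1}.) Given $x\in\calW$ and $H$, there are an affinoid neighborhood $\Omega$ of $x$ and $H'\geq H$ such that the locus $\hgt(s)\leq H'$ is open and closed in $\calE|_\Omega$ and finite over $\Omega$. The forms on this locus make up a finite projective $\calO(\Omega)$-module. The space $\calE$ is equidimensional of dimension $n$.
\item[(E2)] (Overconvergence \cite{BC,Ch3,Po}.) On a reduced affinoid with ring $A$ in $\calE$, the $(\varphi,\Gamma)$-module of $\rho$ over the Robba ring comes from a free \'etale module over the ring of overconvergent series with coefficients in $A^\circ$. Modulo the topologically nilpotent elements of $A$, this module is the base change of $\overline D$.
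\item[(E3)] (Triangulation \cite[\S6.3]{KPX}.) Over a Zariski dense open subset of $\calE$, the $(\varphi,\Gamma)$-module has a triangulation with parameters $\delta_i$, up to line bundles on the base. At every rigid point it has a triangulation whose parameters differ from the $\delta_i$ by algebraic characters.
\item[(E4)] (BGG resolution \cite{Jo}, \cite[\S3.3]{Ur}.) Let $\ve+\lambda$ be classical. Fix an eigensystem of $\TT_\gm$ and an $n$-tuple $\delta^{\rm sm}$ of characters of $\QQ_p^\times$ extending $\ve$. For $w\in\mathfrak S_n$, let $c_w$ be the multiplicity in $S(\ve+w\lambda)$ of this eigensystem with parameter $\delta^{\rm sm}x^{w\lambda}$. Then $\sum_w\operatorname{sgn}(w)c_w$ is its multiplicity, with parameter $\delta^{\rm sm}x^{\lambda}$, in the classical forms.
\item[(E5)] There are $\sum_\nu m_\lambda(\nu)\,d(\ve+\nu)$ classical eigenforms of weight $\ve+\lambda$, and they satisfy $|s(f)|\leq\lambda_1-\lambda_n$.
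\end{enumerate}
In (E4) and (E5), classical forms have Iwahori level and tame nebentypus, so they all have finite slope. The count in (E5) comes from reducing $V_\lambda$ modulo $p$, since forms of neat level are an exact functor of the coefficients. The bound comes from weak admissibility.

\begin{convention}
From now on, constants and $O(\cdot)$ depend only on $n$, and $p\geq7$ is large in terms of these constants. For two $n$-tuples $a,a'$ which have images in $\RR/q_k\ZZ$, we write $\dist_k(a,a')$ for their distance as multisets:
\[
\dist_k(a,a'):=\min_{w\in\mathfrak S_n}\max_i\ \bigl(\text{distance from $a_i$ to $a'_{w(i)}$ in $\RR/q_k\ZZ$}\bigr).
\]
\end{convention}

\section{The exponent criterion}\label{S3}

We begin with the combinatorial reason why exponents cannot drift.

\begin{lemma}\label{rigid}
Let $A\geq1$ and $p-1>128n^2A$, and let $m\geq0$ be an integer. Suppose that $x_0,\dots,x_J$ are equipped with $n$-tuples $a^{(k)}(x_i)$ in $\RR/q_k\ZZ$ for $0\leq k\leq m$. Suppose that, for a fixed tuple $\alpha$ and all $k'\leq k\leq m$,
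\begin{gather*}
\dist_0(a^{(0)}(x_i),\alpha)\leq A,\qquad \dist_{k'}(a^{(k)}(x_i),a^{(k')}(x_i))\leq A(k+1),\\
\dist_k(a^{(k)}(x_i),a^{(k)}(x_{i+1}))\leq A(k+1).
\end{gather*}
Then $E_k:=\max_i\dist_k(a^{(k)}(x_i),a^{(k)}(x_0))$ is at most $16nA(k+1)$.
\end{lemma}
\begin{proof}
We have $E_0\leq2A$. For $k\geq1$, put $k':=\lfloor k/8n\rfloor$ and $B:=E_{k'}+2A(k+1)$. If $k\geq8n$, then $k'+1\leq k/4n$. So in all cases induction gives
\[
2nB\leq16nA(k+1)\leq128n^2A(k'+1)<q_{k'}.
\]
Take the preimage of $a^{(k')}(x_0)$ in $\RR/q_k\ZZ$, and let $\mathcal N$ be its closed $B$-neighborhood. The preimage has at most $n$ points in each period $q_{k'}$. Hence the components of $\mathcal N$ are arcs of length at most $2nB$. Every entry of $a^{(k)}(x_i)$ lies in $\mathcal N$ together with its $A(k+1)$-neighborhood. Thus the number of entries in each arc does not depend on $i$, and $E_k\leq2nB$.
\end{proof}

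The next proposition is proved at the end of \S\ref{S43}. We assume it for the rest of this section.

\begin{proposition}\label{key}
There are a constant $A\geq1$ and
\begin{itemize}
\item a tuple $\alpha\in(\ZZ/(p-1)\ZZ)^n$;
\item for each $\chi\in(\ZZ/(p-1)\ZZ)^n$, a locally finite multiset $\calL(\chi)$ of points $N\in\RR^n$ with $\hgt(N)\geq0$;
\item for each $\kappa\in\XX^n$, an injection $f\mapsto N(f)$ from $S(\kappa)$ to $\calL(\kappa)$;
\item for each $f\in S(\kappa)$ and $k\geq0$, a tuple $a^{(k)}(f)\in(\ZZ/q_k\ZZ)^n$ which depends only on the eigensystem of $\TT_\gm$ on $f$;
\end{itemize}
with the following properties.
\begin{enumerate}
\item $\dist_0(\chi-N,\alpha)\leq A$ for $N\in\calL(\chi)$, and $\dist_0(\chi,\alpha)\leq A$ whenever $d(\chi)\neq0$.
\item $\dist_k(a^{(k)}(f),\kappa-N(f))\leq A(k+1)$ for all $k\geq0$.
\item Suppose that $h\geq AM_\kappa(h)$. Then every $N\in\calL(\kappa)$ with $|N|\leq\frac54h$ lies in the image. If $|N(f)|\leq\frac54h$ or $|s(f)|\leq\frac54h$, then $|s(f)-N(f)|\leq AM_\kappa(h)$.
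\end{enumerate}
\end{proposition}

\begin{notation}
Let $\ve+\lambda$ be classical with $\ve$ regular. For $f\in S(\ve+w\lambda)$, put $\nu_f:=w\lambda-N(f)$. If $f\in S(\ve+w\lambda)$ and $f'\in S(\ve+w'\lambda)$ have the same eigensystem of $\TT_\gm$, then Proposition~\ref{key}(2) gives
\begin{equation}\label{same}
\dist_k(\ve+\nu_f,\ve+\nu_{f'})\leq2A(k+1)\quad\text{for all }k.
\end{equation}
For $i\neq j$, the class of $\ve_i-\ve_j$ modulo $q_k$ is a nonzero multiple of $p^k$. In particular,
\begin{equation}\label{Mreg}
M_{\ve+w\lambda}(h)\leq1+\log_p(2|\lambda|+6nph),
\end{equation}
so $S(\ve+w\lambda)\to\calL(\ve+w\lambda)$ is bijective. We call $\nu\in\RR^n$ \emph{separated} if, for each $k\geq1$, the entries of $\ve+\nu$ are more than $4A(k+2)$ apart in $\RR/q_k\ZZ$.
\end{notation}

\begin{lemma}[The exponent criterion]\label{criterion}
If $f$ and $f'$ are as in \eqref{same} and $\nu_f$ is separated, then $|\nu_f-\nu_{f'}|\leq4A$.
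\end{lemma}
\begin{proof}
Suppose that $|\nu_f-\nu_{f'}|\leq2A(k+2)$ for some $k\geq1$. By separation, the permutation which realizes \eqref{same} is the identity. As $4A(k+2)<q_k$, it follows that $|\nu_f-\nu_{f'}|\leq2A(k+1)$. Now descend to $k=1$.
\end{proof}

\begin{proposition}\label{count}
For each $\chi$ there is a bijection $\calL(\chi)\to\Gh(\chi)$ which moves points by $O(1)$.
\end{proposition}
\begin{proof}
First suppose that $|\lambda|\leq n^2$ and $\ve$ is regular. By (E5), \eqref{Mreg} and Proposition~\ref{key}(3), the classical forms of weight $\ve+\lambda$ have $\nu_f=O(1)$. Let $R_0\geq\max(4A,n^2)$ be a constant which bounds all these $|\nu_f|$.

Start with $R=R_0$ and with the set $Z\subset(\RR/(p-1)\ZZ)^n$ of permutations of $\alpha$. While two points of $Z$ are less than $10R$ apart, delete one of them and multiply $R$ by $11$. At the end $R=O(1)$, and every permutation of $\alpha$ is within $R$ of $Z$. For $z\in Z$ and $x\in\RR^n$ we then have
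\begin{equation}\label{gap}
\dist_0(z+x,\alpha)\leq A\ \text{ and }\ |x|<8R\quad\Longrightarrow\quad|x|\leq2R.
\end{equation}
For $z\in Z$ and $N\in\ZZ^n$, let $c(z,N)$ and $g(z,N)$ be the numbers of points of $\calL(z+N)$ and of $\Gh(z+N)$ within $2R$ of $N$. The balls with $z+N\equiv\chi$ are disjoint, and they cover $\calL(\chi)$ and $\Gh(\chi)$ by Proposition~\ref{key}(1). So it suffices to prove that $c=g$. Both vanish when $\hgt(N)$ is very negative, and we use induction on $\hgt(N)$.

Fix $(z,N)$. Given a strictly decreasing $\lambda$, put $\nu_0:=\lambda-N$, and let $\ve$ be the tame weight with $\ve+\nu_0\equiv z$. Let $\mathcal B$ be the closed ball of radius $2R$ about $\nu_0$. We will choose $\lambda$ such that
\begin{enumerate}
\item[(a)] $\ve$ is regular and every point of $\mathcal B$ is separated;
\item[(b)] the number of classical $f$ of weight $\ve+\lambda$ with $\nu_f\in\mathcal B$ is $\sum_{\nu\in\mathcal B}m_\lambda(\nu)\,d(\ve+\nu)$.
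\end{enumerate}
Granting this, put $N_w:=N-(\lambda-w\lambda)$. Then $c(z,N_w)$ counts the $f\in S(\ve+w\lambda)$ with $\nu_f\in\mathcal B$. By (a), Lemma~\ref{criterion} and \eqref{gap}, the condition $\nu_f\in\mathcal B$ depends only on the eigensystem of $\TT_\gm$. Combining (E4), (b) and Kostant's formula
\begin{equation}\label{kostant}
m_\lambda(\nu)=\sum_w\operatorname{sgn}(w)\calP(w\lambda-\nu),
\end{equation}
we obtain
\[
\sum_w\operatorname{sgn}(w)\,c(z,N_w)=\sum_w\operatorname{sgn}(w)\,g(z,N_w).
\]
Since $\hgt(N_w)<\hgt(N)$ for $w\neq1$, this gives $c(z,N)=g(z,N)$. It remains to choose $\lambda$. We take $\lambda_i\in((n-i)T,(n-i+1)T]$ for a suitable integer $T$.

\textbf{Case 1.} $|N|\leq\sqrt p$. Take $T=n$, and choose the $\lambda_i$ one after another so that $\ve$ is regular. The entries of $\ve$ are at least $p^k$ apart modulo $q_k$, and the points of $\mathcal B$ are $O(\sqrt p)$. This gives (a). All the classical $\nu_f$, and all $\nu$ with $m_\lambda(\nu)d(\ve+\nu)\neq0$, have norm at most $R$. By \eqref{gap}, either all of them lie in $\mathcal B$ or none does. So (b) follows from (E5).

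\textbf{Case 2.} $|N|>\sqrt p$. Take $T=\lfloor|N|/2n\rfloor$. If $\ve$ is regular, separation holds automatically at the levels $k$ with $p^k\geq8|N|$. At any other level $k\geq1$, it suffices that the differences of the entries of $\nu_0$ be more than $4A(k+2)+4R$ away from $p^k\ZZ$. This excludes a proportion $O(k(p^{-k}+T^{-1}))$ of the $\lambda$. Regularity excludes a proportion $O(p^{-1}+T^{-1})$. The total is
\[
O\bigl(p^{-1}+(1+\log_p|N|)^2/|N|\bigr)<1,
\]
so some $\lambda$ satisfies (a). If $f\in S(\ve+\lambda)$ and $\nu_f\in\mathcal B$, then $s(f)=N+O(1+\log_p|N|)$ by \eqref{Mreg} and Proposition~\ref{key}(3). Since $\lambda_1-\lambda_n\leq|N|/2$, such an $f$ is not classical, by (E5). For the same reason $m_\lambda$ vanishes on $\mathcal B$. Both numbers in (b) are therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Compose $f\mapsto N(f)$ with the bijection of Proposition~\ref{count}. If $C$ is large, $|\mu(f)|\leq h$ implies $|N(f)|\leq\frac54h$, and likewise for all ghost slopes. Now apply Proposition~\ref{key}(3).
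\end{proof}

\begin{proof}[Proof of Theorem~\ref{classical}]
Let $A'\geq2A$ be a constant which bounds the displacement in Proposition~\ref{count}. On the set of $\nu\in\RR^n$ with $\dist_0(\ve+\nu,\alpha)\leq A$, consider the equivalence relation generated by
\[
\dist_k(\ve+\nu,\ve+\nu')\leq A'(k+1)\quad\text{for all }k.
\]
By Lemma~\ref{rigid}, equivalent points satisfy this inequality with $16nA'$ in place of $A'$. Take the least $k\geq1$ with $p^k\geq4(|\nu|+|\nu'|)$. As $\ve$ is regular, the matching permutation at this level is the identity, and $|\nu-\nu'|=O(k)$. Hence the class of $\nu$ has diameter $O(1+\log_p(1+|\nu|))$.

By \eqref{same}, the class of $\nu_f$ depends only on the eigensystem of $\TT_\gm$. By Proposition~\ref{count}, the number of $f\in S(\ve+w\lambda)$ with $\nu_f$ in a given class is the sum of $\calP(w\lambda-\nu)d(\ve+\nu)$ over that class. So (E4) and \eqref{kostant} show that the class contains $\nu_f$ for exactly $\sum m_\lambda(\nu)d(\ve+\nu)$ classical forms $f$, the sum being over the class. Choose a bijection in each class. Finally, $s(f)=\lambda-\nu_f+O(1+\log_p(1+|\lambda|))$ for classical $f$, by (E5), \eqref{Mreg} and Proposition~\ref{key}(3).
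\end{proof}

\begin{proof}[Proof of Corollary~\ref{weyl}]
Theorem~\ref{main} applies to every large $h$, which gives (1). Ghost slopes are parametrized by the tuples $(x_\beta)\in\ZZ_{\geq0}^e$ indexed by positive roots, with the periodic weight $d(\kappa-\sum x_\beta\beta)$. For (2), count them in the simplex $\sum x_\beta\hgt(\beta)\leq h$, and use $\prod_\beta\hgt(\beta)=1!\,2!\cdots(n-1)!$. For (3), use $\calP(\mu)\ll(1+|\mu|)^{e-n+1}$.
\end{proof}

\section{Proof of Proposition~\ref{key}}

\subsection{Some general results}
Let $L$ be a complete valued extension of $E$. We enlarge it whenever we need a scalar of a prescribed valuation.

\begin{lemma}\label{riesz}
Let $X$ be a bounded operator on an $L$-Banach space $W$. Suppose that $z-X$ is invertible on $W\langle z,z^{-1}\rangle$, with inverse of norm at most $B$. Let $Px$ be the coefficient of $z^{-1}$ in $(z-X)^{-1}x$. Then $P$ is a projector onto $\{x\mid X^Nx\to0\}$, and
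\[
\|P\|\leq B,\qquad\|x-Px\|\leq B\|X^Nx\|\quad(N\geq1).
\]
The formation of $P$ is compatible with bounded maps commuting with $X$.
\end{lemma}
\begin{proof}
For $N\geq0$, the coefficient of $z^{-N-1}$ in $(z-X)^{-1}x$ is $X^NPx$, so $X^NPx\to0$. The second inequality follows from $(z-X)\sum_{0\le i<N}X^ixz^{-i-1}=x-X^Nxz^{-N}$. It shows that $Px=x$ when $X^Nx\to0$. The other assertions are clear.
\end{proof}

\begin{notation}
Let $\calR^I$ be the ring of Laurent series over $L$ which converge for $v(\pi)\in I$. Let $F^r$ be the completion of $L(\pi)$ for the Gauss valuation with $v(\pi)=r$. The operator $\varphi$ and the group $\Gamma=\ZZ_p^\times$ act in the usual way, by raising $1+\pi$ to a power. Let $\gamma:=\exp(p)\in\Gamma$, let $\Delta\subset\Gamma$ be the torsion subgroup, and let $\omega$ be the Teichm\"uller character.

For a closed interval $I\subset(0,\frac p{p-1})$, $r\in I$ and $j\geq0$, put
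\[
B_j:=\calR^{I/p^j},\qquad F_j:=F^{r/p^j}.
\]
We regard the isometries $\varphi:B_j\to B_{j+1}$ and $\varphi:F_j\to F_{j+1}$ as inclusions, and we write $v_r$ for the valuation on all the $F_j$. Let $\pi_j$ be the variable of $B_j$, and put $\pi:=\pi_0$. For $a\in p^{-j}\ZZ_p$, put $[a]:=(1+\pi_j)^{p^ja}$. Then $B_j=\bigoplus[a]B_0$ and $F_j=\bigoplus[a]F_0$, where $a$ runs over $p^{-j}\ZZ\cap[0,1)$. These $[a]$ have the same $\ZZ$-span as the orthogonal basis $(\pi_j^i)_{0\le i<p^j}$. Hence
\begin{equation}\label{maxnorm}
\min_av_r(x_a)\leq v_r\Bigl(\sum[a]x_a\Bigr)\leq\min_av_r(x_a)+r\qquad(x_a\in F_0).
\end{equation}
If $I\subset(\frac1{p-1},\frac p{p-1})$, then $t:=\log(1+\pi)$ is another coordinate for $B_0$. It satisfies $v_r(t)=r$, and $\Gamma$ acts on it by scaling.
\end{notation}

\begin{lemma}\label{resolvent}
Let $\xi\in\calO_L$, $c\in L^\times$ and $X:=(\gamma-e^{p\xi})/c$. In both of the following cases, Lemma~\ref{riesz} applies to $B_j$ and $F_j$, and $P$ kills $[a]B_0$ for $a\notin\ZZ_p$.
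\begin{enumerate}
\item[(A)] We have $v(c)=1+u$, where $u\geq-\frac14$ and $u\neq v(x-\xi)$ for all $x\in\ZZ_p$. Moreover $I\subset(\frac1{p-1},1+\sigma)$, where $\sigma:=\int_{\ZZ_p}\min(u,v(x-\xi))\,dx$. Then we can take $B=p^2$, and $PB_j$ consists of the series $\sum c_Nt^N\in B_0$ supported on $v(N-\xi)>u$.
\item[(B)] We have $I\subset[r_1,\frac54r_1]\cap(0,\frac12]$ and $v(c)=\frac32r_1$. Then we can take $B=p^r$ on $F_j$, and $PB_j=B_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the norm $\max_a|x_a|$, which costs a factor $p^r$ by \eqref{maxnorm}. All the series below converge uniformly for $r\in I$, so they treat $B_j$ and $F_j$ together. Put $Y:=e^{p\xi}+cz$, so that $z-X=(Y-\gamma)/c$.

\emph{The summand $F_0$.} In case (B), the operator $\gamma-1$ on $F_0$ has valuation at least $v_r(\gamma(\pi)/\pi-1)\geq\min(1,(p-1)r)\geq2r$. So $\|X\|<1$ and $P=1$.

In case (A), put $\theta:=t\,d/dt$. The operators $\binom\theta i$ have norm at most $1$ on $F_0$. By Mahler's theorem, every continuous function $g:\ZZ_p\to L\langle z,z^{-1}\rangle$ defines an operator $g(\theta)$ of norm at most $\sup|g|$, and $\gamma=e^{p\theta}$. The function $z-(e^{px}-e^{p\xi})/c$ of $x$ has a continuous inverse of norm at most $1$. This inverts $z-X$, and evaluating on $t^N$ determines $P$.

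\emph{The other summands.} For $i\geq1$, let $W_i$ be the sum of the $[a]F_0$ with $v(a)=-i$. We show that $Y-\gamma$ has an inverse on $W_i$ which is a power series in $z$. Then $P=0$ on $W_i$.

Put $\gamma_i:=\gamma^{p^{i-1}}$. We have $\gamma_i([a]x)=[a][a']\gamma_i(x)$ with $a'\in\ZZ_p^\times$, and $[a']-1$ is a unit of $B_0$ of valuation $r$. In case (B), and in case (A) with $i\geq2$, both $Y^{p^{i-1}}-1$ and the operator $\gamma_i-1$ on $F_0$ have valuation greater than $r$. So $Y^{p^{i-1}}-\gamma_i$ has an inverse of norm $p^r$ on $W_i$. Its factor $Y-\gamma$ then has an inverse of norm at most $p^r$.

There remains case (A) with $i=1$. Write $Y=e^{py}$, where $y-\xi\in L\langle z\rangle$ has valuation at least $u$. On the coefficient of $[a]$, the element $\gamma$ acts as $\exp(p(\theta+at))$; the series converges because $r>\frac1{p-1}$. So $\gamma-Y$ is $p(\theta-y+at)$ times an invertible isometry. Formally,
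\[
(\theta-y+at)^{-1}=\sum_{N\geq0}(-1)^N(at)^{-N-1}\prod_{l=1}^N(\theta-y-l).
\]
Among $N$ consecutive integers, a residue class modulo $p^b$ occurs at least $Np^{-b}-1$ times. So the product has valuation at least $N\sigma-\max(u,0)$. Since $v_r(at)=r-1<\sigma$, the series converges, and $(Y-\gamma)^{-1}$ has norm at most $p^{r+\max(u,0)}$. Multiplying these bounds by $|c|$ gives the stated values of $B$.
\end{proof}

\subsection{Frames and exponents}

\begin{notdef}
Let $D^\dagger$ be a free \'etale $(\varphi,\Gamma)$-module of rank $n$ over the overconvergent series with coefficients in $\calO_L$. Suppose that its reduction is the base change of $\overline D$ to $k_L(\!(\pi)\!)$, where $k_L$ is the residue field of $L$. Suppose that its extension $D$ to the Robba ring has a triangulation $\Fil_\bullet$ with parameters $\delta_i$. Write $\delta_i(\gamma)=e^{p\xi_i}$ and $s_i:=v(\delta_i(p))$.

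(1) We say that $D$ has \emph{depth at least $m\geq0$ over $\kappa\in\XX^n$} if $\delta_i|_\Delta=\omega^{\kappa_i}$ and $v(\xi_i-\kappa_i)\geq m$ for all $i$. The depth is \emph{exactly} $m$ if moreover $v(\xi_i-\xi_j-x)\leq m$ for all $i\neq j$ and $x\in\ZZ_p$. We always assume that the depth is at least $0$.

(2) A basis $b$ of $D^\dagger$ defines valuations $v^b_r$ on $D\otimes F^r$ for small $r$. The matrices of $\varphi$, $\gamma$, the elements of $\Delta$, and their inverses have valuation at least $-A_br$, for some $A_b$ depending on $b$. Hence
\[
v_r(x):=\lim_{i\to\infty}v^b_{r/p^i}(\varphi^ix)
\]
exists, and $|v_r-v_r^b|\leq A_br$. It does not depend on $b$, and $\varphi$, $\gamma$ and $\Delta$ preserve it. The same applies to exterior powers. For every section $x$, the function $r\mapsto v_r(x)$ is concave.

(3) Put $D^I:=D\otimes B_j$, with $j$ large. As for $B_j$, we write $v_r$ for its valuation at the radius $r/p^j$, and we may increase $j$ by means of $\varphi$. We take $j$ so large that this valuation and its exterior powers are within $r$ of those defined by $b$.

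(4) Let $\ell_i$ be a generator of $\bigwedge^i\Fil_i$ on which $(\varphi,\Gamma)$ acts by $\delta_1\cdots\delta_i$. The function $f_i(r):=v_r(\ell_i)$ extends to a concave function on $(0,\infty)$ with
\[
f_i(pr)=f_i(r)+S_i,\qquad S_i:=s_1+\dots+s_i.
\]
Therefore $S_i\geq0$, $f_i$ is non-decreasing, and $f_n$ is constant. Put $f_0:=0$. Then $f_i-f_{i-1}$ is the valuation of a generator $\overline e_i$ of $\Fil_i/\Fil_{i-1}$ of character $\delta_i$.

(5) Let $I_0:=[\frac14,\frac12]$. Define $N(D)=(N_1,\dots,N_n)\in\RR^n$ by requiring that $N_1+\dots+N_i$ be the slope of the chord of $f_i$ over $I_0$. Let $\dfc(D)$ be the largest distance on $I_0$ between any $f_i$ and its chord. Concavity gives
\begin{equation}\label{crude}
f_i(\tfrac12)-f_i(\tfrac14)\leq S_i\leq p(N_1+\dots+N_i),\qquad0\leq f_i'(r)\leq pS_i\ \text{ for }r\geq\tfrac1{p-1}.
\end{equation}

(6) Put $\sigma(u):=\int_{\ZZ_p}\min(u,v(x))\,dx$. For $u\geq0$ we have $\frac1{p-1}-\sigma(u)\leq p^{-\lfloor u\rfloor}$.
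\end{notdef}

\begin{lemma}\label{decomp}
Let $u\geq-\frac14$ be a non-integer. Suppose that the depth is at least $m$, where $m\geq\lceil u\rceil$, or that it is exactly $m<u$. Let $I\subset(\frac1{p-1},1+\sigma(\min(u,m)))$. Each disc $\beta=\{x\mid v(x-\xi)>u\}$ with $\xi\in\bigcup_i(\xi_i+\ZZ_p)$ gives a projector $P_\beta$ of $D^I$, attached to $(\gamma-e^{p\xi})/c$ with $v(c)=1+u$. These have the following properties.
\begin{enumerate}
\item For each $r\in I$, the bounds of Lemma~\ref{riesz} hold for $v_r$ with $B=p^{O(u+1)}$.
\item The $P_\beta$ are mutually orthogonal. The image $D_0$ of $\sum P_\beta$ is a free $B_0$-module with graded pieces $B_0\overline e_i$.
\item We have $D^I=\bigoplus[a]D_0$, and $P_\beta$ kills $[a]D_0$ for $a\notin\ZZ_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma~\ref{resolvent}(A), with center $\xi-\xi_i$, applies to the $i$-th graded piece. Since $\gamma$ is an isometry, $\|X\|\leq p^{1+u}$. So the triangular operator $z-X$ has an inverse of norm at most $p^{2n+(n-1)(1+u)}$. This proves (1).

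The $P_\beta$ commute and preserve the filtration. An idempotent which vanishes on the graded pieces is zero, and this gives the orthogonality. Multiplication by $t$ maps the image of $P_\beta$ onto that of $P_{\beta+1}$. So the closed subspace $D_0$ is a $B_0$-module, and its graded pieces are given by Lemma~\ref{resolvent}(A). Finally, $\bigoplus_{a\neq0}[a]D_0$ is stable under $\gamma$, and $P_\beta$ vanishes on its graded pieces.
\end{proof}

\begin{definition}
Let the depth be at least an integer $k\geq0$, and let $I_0\subset I\subset(\frac1{p-1},1+\sigma(k-\frac14))$. An element $x\in D^I$ is \emph{pure of level $k$ and class $a\in\ZZ/q_k\ZZ$} if $\Delta$ acts on it by $\omega^a$ and
\[
\bigl(p^{-k-3/4}(\gamma-e^{pa})\bigr)^Nx\longrightarrow0 .
\]
A \emph{$\tau$-frame of level $k$ on $I$} is a family of pure elements $x_1,\dots,x_n$ such that
\[
\Bigl|v_r\Bigl(\sum g_lx_l\Bigr)-\min_lv_r(g_l)\Bigr|\leq\tau\qquad\text{for all }r\in I\text{ and }(g_l)\in F_j^n\setminus\{0\}.
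\]
\end{definition}

These notions do not involve the triangulation, and purity makes sense in exterior powers and subquotients. Purity of level $k$ implies purity of every lower level. Wedge products of pure elements are pure and their classes add, because
\[
\gamma\otimes\gamma-e^{p(a+a')}=(\gamma-e^{pa})\otimes\gamma+e^{pa}\otimes(\gamma-e^{pa'}).
\]
By Lemma~\ref{resolvent}(A),
\begin{equation}\label{pure}
g\,\overline e_i\text{ is pure of class }a\iff g=\sum_{N\equiv a-\kappa_i\ (q_k)}c_Nt^N,
\end{equation}
and likewise for $\ell_n$, with $\sum\kappa_i$ in place of $\kappa_i$.

To recognize a frame, it suffices to check that
\begin{equation}\label{test}
v_r(x_l)\geq-\tau\ \ (r\in I),\qquad v_{3/8}(x_1\wedge\dots\wedge x_n)\leq\tau.
\end{equation}
Indeed, concavity then gives $v_r(x_1\wedge\dots\wedge x_n)=O(\tau)$ on all of $I$, and Cramer's rule shows that the $x_l$ form an $O(\tau)$-frame.

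\begin{lemma}\label{exist}
There is an $O(k+1)$-frame of level $k$ on $I$.
\end{lemma}
\begin{proof}
Use Lemma~\ref{decomp} with $u=k-\frac14$, together with the projectors of $\Delta$. They express each basis vector $b_l$ as a sum of terms $[a]x$, where $x$ is a pure component of $[-a]b_l$ and $v_r(x)\geq-O(k+1)$. Expand $b_1\wedge\dots\wedge b_n$, whose valuation is $O(1)$. One of the terms satisfies \eqref{test}.
\end{proof}

We let $a^{(k)}(D)\in(\ZZ/q_k\ZZ)^n$ be the tuple of classes of one such frame on $I_0$, and we call it the \emph{exponent of level $k$}.

\begin{lemma}\label{compare}
Let $\tau\geq1$, and let $a$ be the tuple of classes of a $\tau$-frame $(x_l)$ of level $k$.
\begin{enumerate}
\item If $a'$ is the tuple of classes of another such frame $(x'_l)$, then $\dist_k(a,a')=O(\tau)$.
\item $\dist_k(a,\kappa-N(D))=O(\tau+\dfc(D))$ and $\dist_k(a,\kappa)=O(\tau+|s|)$.
\end{enumerate}
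\end{lemma}
\begin{proof}
For $0\leq i\leq n$, put $y_i:=x'_1\wedge\dots\wedge x'_i$ in (1), and $y_i:=\ell_i$ in (2). Then $y_i$ is pure, say of class $c_i$. On $I_0$, the function $v_r(y_i)$ is within $O(\tau')$ of an affine function of some slope $n_i$. In (1), take $n_i=0$ and $\tau'=\tau$. In (2), take either $n_i=N_1+\dots+N_i$ and $\tau'=\tau+\dfc(D)$, or $n_i=0$ and $\tau'=\tau+|s|$.

The $y_i$ define a flag. At $r=\frac38$, reduce this flag in the lattice spanned by the $x_l$. We can reorder the $x_l$ so that, for each $i$, the reductions of $x_{i+1},\dots,x_n$ span a complement to its $i$-th step. Write
\[
y_i\wedge x_{i+1}\wedge\dots\wedge x_n=g_i\ell_n.
\]
Its valuation is at least $v_r(y_i)-O(\tau)$ on $I_0$, and at most $v_r(y_i)+O(\tau)$ at $r=\frac38$. So a monomial of $g_i$ which is dominant at $\frac38$ has exponent $n_i+O(\tau')$. By \eqref{pure},
\[
c_i+a_{i+1}+\dots+a_n\equiv\textstyle\sum_l\kappa_l+n_i+O(\tau')\pmod{q_k}.
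\]
Subtracting consecutive congruences proves the lemma.
\end{proof}

\begin{lemma}\label{residual}
There is $\alpha\in(\ZZ/(p-1)\ZZ)^n$, depending only on $\overline D$, such that $\dist_0(a^{(0)}(D),\alpha)=O(1)$.
\end{lemma}
\begin{proof}
On $\overline D$, put $\overline v(x):=\lim_ip^{-i}v_\pi(\varphi^ix)$, computed in any basis. This is a $\Delta$-invariant valuation on a vector space over a local field, and $\Delta$ has order prime to $p$. So there is an orthogonal basis of $\Delta$-eigenvectors with valuations in $[0,1)$. Let $\omega^{\alpha_1},\dots,\omega^{\alpha_n}$ be their characters. The basis remains orthogonal over $k_L(\!(\pi)\!)$, since $\varphi$ is $k_L$-linear.

Cover $(0,\frac12]$ by overlapping intervals as in Lemma~\ref{resolvent}(B). As in Lemma~\ref{decomp}, each interval carries a projector, and its norm for $v_r$ is $p^{O(r)}$. Two commuting idempotents which agree on the graded pieces are equal. So these projectors glue to an operator $P$ over $(0,\frac12]$, and on $I_0$ it is the projector of Lemma~\ref{decomp} for $u=-\frac14$. For the same reason, $P=\varphi^j\psi^j$ for small $r$, where $\psi$ is the usual left inverse of $\varphi$.

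Expand $b_1\wedge\dots\wedge b_n$ as in Lemma~\ref{exist}. There are finitely many terms. So we can choose $\Delta$-components $x_l$ of elements $P([-a]b_l)$ such that
\[
v_r(x_l)\geq-O(r)\ \text{ on }(0,\tfrac12],\qquad v_r(x_1\wedge\dots\wedge x_n)\leq r
\]
where the second inequality holds along a sequence $r\to0$. By concavity it then holds for all $r\leq\frac12$. Thus $(x_l)$ is an $O(1)$-frame of level $0$. Let $a_l$ be its classes.

Since $\psi$ preserves $D^\dagger$, we have $x_l=\varphi^j(x'_l)$ with $x'_l\in D^\dagger$. For $x\in D^\dagger$, the ratio $v_r(x)/r$ tends to $\overline v(\overline x)$ as $r\to0$. Indeed, this is clear for $v^b_r$ and $v_\pi$, and the limit which defines $v_r/r$ is uniform in $r$. The same holds in $\bigwedge^nD^\dagger$. Hence the matrix of the $\overline x'_l$ in the orthogonal basis has entries of $\pi$-adic valuation at least $-O(1)$, and determinant of valuation at most $1$. So for some permutation $w$, all the entries in positions $(w(l),l)$ have valuation $O(1)$. The group $\Delta$ acts on such an entry by $\omega^{a_l-\alpha_{w(l)}}$, so its valuation is congruent to $a_l-\alpha_{w(l)}$ modulo $p-1$. We conclude by Lemma~\ref{compare}(1).
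\end{proof}

The next two lemmas compare $N(D)$ with the slope vector.

\begin{lemma}\label{shallow}
If the depth is exactly $m<\infty$, then
\[
\dfc(D)=O(m+1),\qquad s=N(D)+O\bigl(m+1+p^{-\lfloor m\rfloor}|N(D)|\bigr).
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{decomp} with $m<u<m+1$, on any closed $I\subset(\frac1{p-1},1+\sigma(m))$. No disc $\beta$ meets two of the sets $\xi_i+\ZZ_p$. Let $Q_i$ be the sum of the $P_\beta$ over the discs which meet $\xi_i+\ZZ_p$. Its image is stable under $t^{\pm1}$, so it is $B_0e_i$ for a lift $e_i\in\Fil_i$ of $\overline e_i$. If $x=\sum_{i,a}[a]g_{i,a}e_i$ with $g_{i,a}\in B_0$, then $g_{i,a}e_i=Q_i([-a]x)$. So the $e_i$ are orthogonal up to $O(m+1)$ for each $v_r$, and
\[
f_i(r)=v_r(e_1)+\dots+v_r(e_i)+O(m+1).
\]
The functions $v_r(e_i)$ are concave, and their sum is constant up to $O(m+1)$. Hence each of them is affine up to $O(m+1)$. The same then holds for $f_i$ on $[\frac1{p-1},1+\sigma(m)]$.

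Finally, $S_i=f_i(\frac p{p-1})-f_i(\frac1{p-1})$ is the increment of $f_i$ over an interval of length $1$. The part of it not yet covered has length at most $p^{-\lfloor m\rfloor}$, and there $0\leq f_i'\leq N_1+\dots+N_i$.
\end{proof}

\begin{lemma}\label{deep}
Suppose that $M_\kappa(h)\leq h$, and put $K:=M_\kappa(h)+2$. If the depth is at least $K$ and $|s|\leq2h$, then $\dfc(D)=O(K)$ and $s=N(D)+O(K)$.
\end{lemma}
\begin{proof}
Put $\Lambda:=2nph$. By \eqref{crude}, the functions $v_r(\overline e_i)$ are $\Lambda$-Lipschitz for $r\geq\frac1{p-1}$. The definition of $M_\kappa(h)$ forces $p^{K-1}>q_{K-2}>3\Lambda$. So Lemma~\ref{exist} gives an $O(K)$-frame $(x_l)$ of level $K$ on an interval $I$ whose complement in $[\frac1{p-1},\frac p{p-1}]$ has length at most $1/\Lambda$.

By Lemma~\ref{compare}(2), we can order the frame so that $x_l$ has class $\kappa_l-N'_l$, where $N'_l\in\ZZ$ and $|N'_l|=O(h)\leq\Lambda$. By the definition of $M_\kappa(h)$, every integer congruent to $\kappa_l-N'_l-\kappa_i$ modulo $q_K$ has absolute value at least $2\Lambda$, with the single exception of $-N'_i$ when $l=i$. We claim that
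\begin{equation}\label{linear}
v_r(\overline e_i)-N'_ir\ \text{ is constant up to $O(K)$ on }[\tfrac1{p-1},\tfrac p{p-1}].
\end{equation}
This implies the lemma. By the Lipschitz bound, we may shrink the interval by $O(K/\Lambda)$ when proving \eqref{linear}; if nothing is left, the claim is trivial.

Let $g_l\overline e_n$ be the image of $x_l$ in $D/\Fil_{n-1}$. The frame property gives
\begin{equation}\label{quot}
\min_lv_r(g_l\overline e_n)=O(K)\qquad(r\in I).
\end{equation}
Consider a monomial $ct^N$ of some $g_l$ with $|N|\geq2\Lambda$. The function $v_r(ct^N\overline e_n)$ is at least $-O(K)$ on $I$, and it is monotone with slopes of absolute value at least $\Lambda$. After we shrink $I$ by a suitable $O(K/\Lambda)$ at both ends, it exceeds the upper bound in \eqref{quot}. By \eqref{pure}, the only other monomial is the term in $t^{-N'_n}$ of $g_n$. So this term strictly dominates all the others, and \eqref{quot} gives \eqref{linear} for $i=n$.

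Moreover $g_n$ is now a unit, and $v_r(g_l/g_n)\geq0$. The elements $x_l-(g_l/g_n)x_n$ with $l<n$ form an $O(K)$-frame of $\Fil_{n-1}$ on the smaller interval, with the same classes as before. Repeating the argument proves \eqref{linear} for all $i$.
\end{proof}

\subsection{Paths on the eigenvariety}\label{S43}

\begin{notation}
Fix $\kappa\in\XX^n$. For $m\in[0,\infty]$, let $\kappa_{[m]}\in\calW$ be the Gauss point of the polydisc $v(\xi_i-\kappa_i)\geq m$ in the component of $\kappa$. These points form a segment. One end is $\kappa_{[\infty]}=\kappa$, and the other end $\kappa_{[0]}$ depends only on $\kappa$ modulo $p-1$. Let $Y\subset\calE$ be the preimage of the segment. Let $Y_m$ be the fiber over $\kappa_{[m]}$, where a point is counted with the dimension of its generalized eigenspace over the completed residue field of $\kappa_{[m]}$. We identify $Y_\infty$ with $S(\kappa)$. A \emph{path} is a continuous map $m\mapsto y(m)\in Y_m$ on a subinterval of $[0,\infty]$.

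By (E2), each $y\in Y$ gives a module $D_y$ over its completed residue field. If $m<\infty$, the point $\kappa_{[m]}$ lies on no nowhere dense analytic subset of any of its neighborhoods. By (E1), $Y_m$ then lies in the open set of (E3). So $D_y$ is triangulated with parameters $\delta_i$ and has depth exactly $m$. The function $N(y):=N(D_y)$ is continuous on $Y\setminus Y_\infty$, because the $\ell_i$ are locally analytic sections and the limit defining $v_r$ is locally uniform.

For $y\in Y_\infty$, (E3) shows that $D_y$ has infinite depth over some element of $\XX^n$. Thus $a^{(k)}(y):=a^{(k)}(D_y)$ is defined whenever $y\in Y_m$ and $k\leq m$. For $m=\infty$ we choose it to depend only on the eigensystem of $\TT_\gm$. This is possible because frames do not involve the triangulation.
\end{notation}

\begin{lemma}\label{constant}
On a path with $m\geq k$, any two points satisfy $\dist_k(a^{(k)}(y),a^{(k)}(y'))=O(k+1)$.
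\end{lemma}
\begin{proof}
By Lemmas~\ref{rigid}, \ref{compare}(1) and \ref{residual}, it suffices to prove this for $y'$ near $y$. Let $(x_l)$ be the chosen frame at $y$, with classes $a_l$, and put $X_l:=p^{-k-3/4}(\gamma-e^{pa_l})$. Let $B$ be the bound of Lemma~\ref{decomp}(1), which is the same at all points. Choose $N$ such that the $X_l^Nx_l$ are very small on $I_0$ in terms of $B$ and $k$.

In a basis given by (E2), approximate the coordinates of $x_l$ by Laurent polynomials whose coefficients are functions defined near $y$. Then project to the $\omega^{a_l}$-eigenspace of $\Delta$. Gauss norms vary continuously with the point, and $v_r$ is within $1$ of the valuation defined by the basis. So at all $y'$ near $y$, the resulting sections $x'_l$ satisfy \eqref{test} with $\tau=O(k+1)$, and the $X_l^Nx'_l$ are still very small. By Lemma~\ref{riesz}, $x'_l$ is very close to a pure element of class $a_l$ at $y'$. These pure elements form an $O(k+1)$-frame at $y'$, and Lemma~\ref{compare}(1) applies.
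\end{proof}

\begin{lemma}\label{path}
Let $y(m)$ be a path.
\begin{enumerate}
\item If $m_0\leq m_1<\infty$, then $N(y(m_1))-N(y(m_0))=O(m_1+1)$.
\item Suppose that $h/M_\kappa(h)$ exceeds a suitable constant, and put $K:=M_\kappa(h)+2$. If $|s(y(m_0))|\leq\frac32h$ for some $m_0\in[K,\infty]$, then $s(y(m))=s(y(m_0))+O(K)$ for all $m\geq K$ on the path.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a piece of the path on which $k\leq m<\infty$ and $\dfc=O(k+1)$. By Lemmas~\ref{compare}(2) and \ref{constant}, each $\kappa_i-N_i(y(m))$ stays within $O(k+1)$ of a fixed set of $n$ points of $\RR/q_k\ZZ$. This neighborhood does not cover the circle, and $N_i$ is continuous. So $N$ varies by $O(k+1)$ on the piece.

(1) By Lemma~\ref{shallow}, this applies to the pieces $[k,2k+1]$ with $k=0,1,3,7,\dots$. The errors form a geometric series.

(2) By Lemma~\ref{deep}, it applies with $k=K$ to every piece on which $K\leq m<\infty$ and $|s|\leq2h$. On such a piece $s=N+O(K)$, so $s$ varies by $O(K)$, which is less than $\frac12h$. As $s$ is continuous, also at $m=\infty$, the norm $|s|$ never reaches $2h$.
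\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Take $\alpha$ from Lemma~\ref{residual}. Let $\calL(\chi)$ be the multiset of the $N(y)$ with $y\in Y_0$, for any $\kappa\equiv\chi$. It is locally finite by \eqref{crude} and (E1). The first assertion of (1) follows from Lemmas~\ref{compare}(2), \ref{residual} and \ref{shallow}. If $d(\chi)\neq0$, then by (E5) there is a form of weight $\ve+\eta\equiv\chi$ with $|s|<n$. By (E1) there are nearby points of finite depth with $|s|<n$. Lemmas~\ref{compare}(2) and \ref{residual} at such a point give the second assertion.

We now construct the injection. Over an affinoid $\Omega$ as in (E1), the points of $Y_m$ with $\hgt(s)\leq H'$ form a multiset of constant size. It depends continuously on $m$. Indeed, the decomposition of a fiber into its points spreads to a neighborhood, by the henselian property of Berkovich local rings \cite[\S2]{Ber}. A path in a symmetric power lifts to the cartesian power \cite[Theorem~II.6.2]{Bre}. So this multiset is the union of finitely many paths.

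Given $H$, divide $[0,\infty]$ into finitely many closed intervals of this kind, and concatenate paths at the endpoints with $\hgt(s)\leq H$. This gives a partial bijection between $Y_\infty$ and $Y_0$ in which matched points are joined by a path. Every unmatched point is the end of a path on which $\hgt(s)$ somewhere exceeds $H$.

Fix $f\in Y_\infty$. The slopes are uniformly bounded on all paths ending at $f$. This holds on a fixed neighborhood of $m=\infty$ by (E1), and on the rest by Lemma~\ref{path}(1) and \eqref{crude}. So $f$ is matched when $H$ is large, and it has only finitely many possible partners.

Next let $h$ and $K$ be as in Lemma~\ref{path}(2), and consider a path with $|N(y(0))|\leq\frac54h$. Lemmas~\ref{path}(1) and \ref{shallow} give $s(y(K))=N(y(0))+O(K)$. Then Lemma~\ref{path}(2) gives
\begin{equation}\label{final}
s(y(m))=N(y(0))+O(K)\qquad(m\geq K).
\end{equation}
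So $y(0)$ is also matched when $H$ is large, with finitely many possible partners. If instead $|s(y(\infty))|\leq\frac54h$, then \eqref{final} follows from Lemmas~\ref{path}(2), \ref{deep} and \ref{path}(1), in this order.

Let $H\to\infty$ and pass to a diagonal subsequence. We obtain an injection $Y_\infty\to Y_0$ in which each $f=y(\infty)$ is joined by a path to its image $y(0)$. Its image contains every $y$ with $|N(y)|\leq\frac54h$, for every $h$ as above. Put $N(f):=N(y(0))$. Then \eqref{final} proves (3). Finally, Lemmas~\ref{compare}(2), \ref{shallow} and \ref{path}(1) give
\[
\dist_k\bigl(a^{(k)}(y(k)),\kappa-N(f)\bigr)=O(k+1),
\]
and Lemma~\ref{constant} allows us to replace $y(k)$ by $f$. This proves (2).
\end{proof}

\end{document}
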